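\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calE}{\mathcal{E}}

\title{Which semialgebraic sets admit rational\\ and polynomial parametrizations?}
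\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1990, Gamboa asked which semialgebraic sets are images of a Euclidean space under a polynomial map, or under a regular map, meaning a rational map without real poles.
We solve the regular problem for all sets with nonempty interior: such a subset of $\RR^n$ is a regular image if and only if any two of its points are joined by an analytic path inside it.
In that case $n+1$ parameters suffice, and this number is optimal.
The same criterion holds for every set whose Zariski closure is rational.
We also determine which full-dimensional sets are polynomial images of a closed ball, a problem posed by Fernando and Ueno, and which two-dimensional planar sets are regular images of the plane.
In dimension two and higher, previous results covered particular families such as polyhedra and their unions, or allowed the larger class of Nash maps.
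Our starting point is the entrywise-squaring lift from nonconvex optimization.
We realize it by rational maps along arbitrary algebraic boundaries, and use openness to glue the resulting local parametrizations without losing any point of their images.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\calX\subseteq\RR^n$ be a semialgebraic set and let $f\colon\RR^n\to\RR$ be a cost function.
Any map $\varphi\colon\calM\to\RR^n$ whose image is exactly $\calX$ produces two problems with the same optimal value:
\begin{align}
    &\min_{y\in\calM}\ f(\varphi(y)), \tag{Q}\label{eq:Q}\\
    &\min_{x\in\calX}\ f(x). \tag{P}\label{eq:P}
\end{align}
Following Levin, Kileel and Boumal~\cite{LKB}, we call $\varphi$ a \emph{lift} of $\calX$.
When $f$ is a polynomial, it is natural to ask for a lift that removes the constraints and keeps the problem algebraic.
There are \textbf{two standard settings}:
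\begin{enumerate}[(a)]
    \item The domain $\calM$ is a linear space and $\varphi$ is polynomial, or rational with no real poles. Then~\eqref{eq:Q} is unconstrained. Gamboa~\cite{Gamboa} asked in 1990 which sets $\calX$ arise this way; see also~\cite{Eisenbud,FG03,FG06}.
    \item The domain $\calM$ is a closed ball and $\varphi$ is polynomial. Then~\eqref{eq:Q} is a polynomial problem with a single ball constraint. Kubjas, Parrilo and Sturmfels~\cite{KPS} studied the planar images of the three-dimensional ball, and Fernando and Ueno~\cite{FU23} posed the problem of characterizing the images in general.
\end{enumerate}
Both problems are hard already for simple sets.
That the open quadrant is a polynomial image of the plane is a main result of~\cite{FG03}, and convex polyhedra are the subject of~\cite{FGU11,FGU19}.

One obstruction is immediate.
In both settings $\calM$ is convex, so any two points of $\calX$ are joined by an analytic path in $\calX$.
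In this paper, we show that for sets with nonempty interior this is the \emph{only} obstruction to a rational lift in setting~(a).
Together with compactness, it is also the only obstruction in setting~(b).

To see where the difficulty lies, consider $\calX=\{x\in\RR^2:x_1^8+x_2^8\leq1\}$.
The framework of~\cite{LKB} studies a lift through its local geometry, notably through whether it is open.
It builds lifts of complicated sets by pulling back simple ones, such as the Hadamard lift $y\mapsto y\odot y$ of the orthant.
For our example, this fiber product construction~\cite[\S4]{LKB} gives the smooth surface $x_1^8+x_2^8+y^2=1$, which folds onto $\calX$.
That surface is of general type, so it has no rational parametrization, and neither does the boundary curve of $\calX$.
Approximating a smooth lift by a polynomial does not help either: an arbitrarily small error can push the image across the boundary of $\calX$, or pull it away from the boundary.

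We resolve this in two steps.
First, we show that the pulled-back Hadamard lift can be realized \emph{locally} by a rational map on a linear space, whatever the algebraic hypersurfaces along which it folds.
Since it is open, finitely many such maps account for all of $\calX$ after a resolution of singularities.
Second, we glue these local lifts by approximation, with an error that vanishes to high order wherever a local lift touches the boundary or fails to be a submersion.
A quantitative form of openness shows that such an error does not cause any point to be lost.
For the set above, we obtain a rational lift to $\RR^2$ and a polynomial lift to the three-dimensional ball.
Its interior has a rational lift to $\RR^3$, but none to $\RR^2$.

Section~\ref{sec:main} contains our definitions and results, and compares them with earlier work.
The two steps are carried out in Sections~\ref{sec:local} and~\ref{sec:gluing}, and are combined in Section~\ref{sec:proofs}.
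We write $\BB^m$ for the closed unit ball of $\RR^m$, $\BB(c,\delta)$ for the closed ball with center $c$ and radius $\delta$, and $\Sph^m$ for the unit sphere of $\RR^{m+1}$.
We use basic facts about semialgebraic sets from~\cite[Ch.~2]{BCR}.

\section{Algebraic lifts and their existence}\label{sec:main}

\begin{definition}\label{def:regular}
A rational map on $\RR^m$ is \emph{regular} on a set $\calM\subseteq\RR^m$ if it can be written as $p/q$, where $p$ is a polynomial map and $q$ is a polynomial with no zero in $\calM$.
A set $\calX$ is a \emph{regular} (resp.\ \emph{polynomial}) \emph{image} of $\calM$ if $\calX=\varphi(\calM)$ for a map $\varphi$ that is regular on $\calM$ (resp.\ polynomial).
\end{definition}

Writing $p/q$ in lowest terms shows that regularity can be checked one point at a time.

\begin{definition}\label{def:paths}
A set $\calX\subseteq\RR^n$ is \emph{connected by analytic paths} if for all $x,x'\in\calX$ there is a map $\gamma$, real analytic on a neighborhood of $[0,1]$, with $\gamma([0,1])\subseteq\calX$, $\gamma(0)=x$ and $\gamma(1)=x'$.
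\end{definition}

Convex sets and connected open sets have this property.
So does the union of two opposite closed quadrants of the plane, although its interior is disconnected.
Every regular image of a convex set is connected by analytic paths, and we address the converse:
\begin{quote}
\textit{When is a semialgebraic set that is connected by analytic paths a regular or polynomial image, and how many parameters are needed?}
\end{quote}

For Nash maps, that is, analytic semialgebraic maps, the answer is known.
Fernando~\cite{F18} proved Shiota's conjecture, showing that a $d$-dimensional semialgebraic set is a Nash image of $\RR^d$ exactly when it is connected by analytic paths.
Carbone and Fernando~\cite{CF24} proved the analogue for compact sets and $\BB^d$.
The criterion in Definition~\ref{def:paths} comes from these works and from~\cite{FU23}.
Nash maps admit local inverses and tubular retractions, whereas regular maps do not, and the number of parameters needed turns out to be different.

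\subsection{Regular images of linear spaces}

An algebraic set $\calZ\subseteq\RR^n$ is \emph{rational} if it is irreducible and birational over $\RR$ to a linear space.
If $\calX$ has nonempty interior, then its Zariski closure is $\RR^n$, so the following theorem applies with $d=n$.

\begin{theorem}\label{thm:regular}
Let $\calX\subseteq\RR^n$ be a semialgebraic set of dimension $d\geq1$ whose Zariski closure is rational. The following are equivalent.
\begin{enumerate}[(a)]
    \item $\calX$ is a regular image of $\RR^m$ for some $m$.
    \item $\calX$ is connected by analytic paths.
    \item $\calX$ is a regular image of $\RR^{d+1}$.
\end{enumerate}
If these hold and $\calX$ is compact, then $\calX$ is a regular image of each of $\BB^d$, $\Sph^d$ and $\RR^d$.
\end{theorem}

The set $\calX$ need not be bounded or locally closed.
The number $d+1$ cannot be lowered for any $d$, see Remark~\ref{rmk:sharp}.

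The case $d=1$ was settled by Fernando~\cite{F14}.
For $d\geq2$, the regular images known to us from earlier work are particular families obtained by explicit constructions, such as balls, convex polyhedra and their interiors~\cite{FG06,FGU11}, and complements of convex polyhedra~\cite{FU14}.
For those families, the cited papers use only $d$ parameters.

\begin{remark}[Scope]\label{rmk:scope}
Some hypothesis on the Zariski closure $\calZ$ of $\calX$ is needed, because the closure of a regular image is unirational.
Applying Theorem~\ref{thm:regular} to $\calX\times\RR^k$ shows that (a) and (b) remain equivalent if $\calZ$ is only stably rational, that is, if $\calZ\times\RR^k$ is rational for some $k$.
We do not treat lower-dimensional sets whose closure is unirational but not stably rational.
\end{remark}

\subsection{Regular images of the plane}

For planar sets, we can say exactly when the extra parameter is needed.
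By a \emph{rational curve} in $\RR^2$ we mean the Zariski closure of the image of a nonconstant rational map $\RR\dashrightarrow\RR^2$.

\begin{theorem}\label{thm:plane}
A semialgebraic set $\calX\subseteq\RR^2$ with nonempty interior is a regular image of $\RR^2$ if and only if it is connected by analytic paths and $\overline{\calX}\setminus\calX$ is contained in a finite union of rational curves.
\end{theorem}

Restrictions of this type on $\overline{\calX}\setminus\calX$ go back to Jelonek~\cite{Jelonek} and to Fernando and Gamboa~\cite{FG06}.
Our contribution is their sufficiency.
Theorems~\ref{thm:regular} and~\ref{thm:plane} determine the least number of parameters for every two-dimensional regular image in the plane: it is two or three, according to the nature of the missing boundary.

\subsection{Polynomial images of balls}

\begin{theorem}\label{thm:ball}
A semialgebraic set $\calX\subseteq\RR^n$ with nonempty interior is a polynomial image of a closed ball if and only if it is compact and connected by analytic paths.
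In that case, it is a polynomial image of $\BB^{n+1}$.
\end{theorem}

Fernando and Ueno~\cite{FU23} proved this for finite unions of full-dimensional polytopes, where they can even use $\BB^n$.
They also proved it for finite unions of ``bricks'', which are sets already known to be polynomial images of a ball and which contract suitably through their interiors.
Theorem~\ref{thm:ball} removes all assumptions on the shape of the pieces.
For $n=2$, it identifies all the two-dimensional ``flattened soccer balls'' of~\cite{KPS}.
It also applies to every convex semialgebraic body, such as the set of correlation matrices or of separable quantum states, viewed in its affine hull.

\subsection{Polynomial images of linear spaces}

Polynomial images of $\RR^m$ obey further restrictions at infinity, and we do not characterize them.
However, Theorem~\ref{thm:regular} gives a large class of them.
Here a cone is a set closed under multiplication by positive scalars.

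\begin{corollary}\label{cor:cones}
Let $\calX\subseteq\RR^n$ be nonempty and semialgebraic, and suppose $\calX+K\subseteq\calX$ for a nonempty open cone $K$.
Then $\calX$ is a polynomial image of $\RR^{n+2}$.
\end{corollary}

For convex polyhedra this is known, with fewer parameters~\cite{FGU19}.
The corollary covers every convex semialgebraic cone with nonempty interior.
Thus copositive matrices, nonnegative forms and hyperbolicity cones all have polynomial parametrizations, as the positive-semidefinite cone does through $R\mapsto RR^\top$.

\section{Constructing local lifts via folds}\label{sec:local}

Throughout Sections~\ref{sec:local} and~\ref{sec:gluing}, the semialgebraic set $\calX$ is connected by analytic paths, and its Zariski closure $\calZ$ is rational of dimension $d\geq1$.
A rational map is \emph{dominant} if its image is Zariski dense in its target.

Fix a birational map $\rho\colon\RR^d\dashrightarrow\calZ$, taken to be the identity if $\calZ=\RR^n$.
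Choose a nonzero polynomial $g$ such that $g\rho$ is polynomial and $\rho$ maps $\{g\neq0\}$ biregularly onto a Zariski open set $\calZ_0\subseteq\calZ$.
The boundary of a semialgebraic subset of $\RR^d$ has dimension less than $d$.
After multiplying $g$ by another nonzero polynomial, we may therefore assume that
\begin{equation}\label{eq:Omega}
    \Omega=\{z\in\RR^d: g(z)\neq0,\ \rho(z)\in\calX\}
\end{equation}
is a union of connected components of $\{g\neq0\}$.
The set $\Omega$ is open and nonempty, it has finitely many components, and $\rho(\Omega)=\calX\cap\calZ_0$.

\subsection{A rational version of the Hadamard lift}

By \emph{local coordinates} we mean a map $u=(u_1,\ldots,u_d)$, regular at $0\in\RR^d$, with $u(0)=0$ and $\D u(0)$ invertible.
The local inverse of $u$ is usually not rational, so composing it with entrywise squaring does not give a rational lift of the curved orthant $\{u\geq0\}$.
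The next lemma gives a substitute.

\begin{lemma}\label{lem:fold}
Let $u$ be local coordinates and let $I\subseteq\{1,\ldots,d\}$.
There are a map $\kappa$, regular at $0$ with $\kappa(0)=0$, and local coordinates $v$ such that
\begin{align*}
    u_i\circ\kappa=e_iv_i^2\quad\textrm{for } i\in I, && u_i\circ\kappa=v_i\quad\textrm{for } i\notin I,
\end{align*}
where each $e_i$ is regular and positive at $0$.
If $i\notin I$ and $u_i$ is linear, then $v_i=u_i$.
Moreover, $\kappa$ maps small neighborhoods of $0$ onto neighborhoods of $0$ in $\{u_i\geq0\textrm{ for all } i\in I\}$.
\end{lemma}
\begin{proof}
Suppose first that $I=\{i\}$, and let $\eta(x)$ be the $i$th column of $\D u(x)^{-1}$.
Expanding in $s$ gives
\[
    u_j(x+s\eta(x))=u_j(x)+s\delta_{ij}+s^2c_j(x,s),
\]
where $c_j$ is regular at $(0,0)$, and $c_j=0$ if $u_j$ is linear.
Fix $\lambda>-c_i(0,0)$ and set
\begin{align*}
    s(x)=-u_i(x)+\lambda u_i(x)^2, && \kappa(x)=x+s(x)\eta(x).
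\end{align*}
Then $u_i\circ\kappa=e_iu_i^2$ with $e_i=\lambda+(1-\lambda u_i)^2c_i(x,s(x))$, which is positive at $0$.
For $j\neq i$, the difference $u_j\circ\kappa-u_j$ is divisible by $u_i^2$.
Hence $v_i=u_i$ and $v_j=u_j\circ\kappa$ for $j\neq i$ are local coordinates with the required properties.

For general $I$, apply this step to one index after another, each time to the newest coordinates, and compose the maps.
For the last claim, use the analytic coordinates $\sqrt{e_i}\,v_i$ ($i\in I$) and $v_i$ ($i\notin I$) on the source, and $u$ on the target.
In these coordinates, $\kappa$ squares the entries indexed by $I$ and preserves the others.
\end{proof}

\subsection{Covering $\calX$ by local lifts}\label{sec:cover}

We now reduce $\calX$ to curved orthants by resolving singularities, as is classical in the study of subanalytic sets~\cite{BM88}.
Identify $\RR^n$ with $\Sph^n\setminus\{\infty\}$ by stereographic projection.
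This identification is biregular, so a map with values in $\calX$ is regular into $\RR^n$ if and only if it is regular into $\Sph^n\subseteq\RR^{n+1}$.
Choose polynomials $p_0,\ldots,p_r$ on $\RR^{n+1}$, none vanishing identically on $\calZ$, such that the zero set of $p_0$ in $\calZ\cup\{\infty\}$ is the complement of $\calZ_0$, and such that their signs determine which points of the Zariski closure of $\calZ$ in $\Sph^n$ belong to $\calX$.

We use Hironaka's principalization theorem~\cite{Hironaka}, \cite[Ch.~3]{Kollar}: a nonzero ideal sheaf on a smooth variety over $\RR$ becomes, after finitely many blow-ups along smooth centers, generated at each point by a monomial in a regular system of parameters.
Apply it first to the base ideal of $\rho$, viewed as a rational map from $\PP^d$ to the projective quadric whose real points form $\Sph^n$.
Then apply it to the pullback of the homogenization of $p_0\cdots p_r$.
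We obtain an iterated blow-up $V$ of $\PP^d$ and a regular map
\[
    \pi\colon V(\RR)\to\Sph^n
\]
induced by $\rho$, such that near every real point each $p_l\circ\pi$ is a unit times a monomial in one common system of parameters.
The space $V(\RR)$ is compact and maps onto $\PP^d(\RR)$, so the image of $\pi$ contains $\calZ_0$.

Every point $\zeta\in V(\RR)$ has a Zariski neighborhood isomorphic to an open subset of affine space.
This is a known fact, and we prove it over $\RR$ in Lemma~\ref{lem:plain}.
We may thus identify $\zeta$ with $0\in\RR^d$, and the system of parameters with local coordinates $u$.
Near $\zeta$, the signs of $u_1,\ldots,u_d$ (positive, negative or zero) determine whether a point is mapped into $\calX$.
We call one of the $2^d$ open orthants defined by $u$ \emph{active} if $\pi$ maps its points near $\zeta$ into $\calX$.
These points are then mapped into $\rho(\Omega)$, because $p_0\circ\pi$ does not vanish on them.

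\begin{lemma}\label{lem:T}
There is a compact set $T\subseteq V(\RR)$ such that $\calX\subseteq\pi(T)$, and such that near each $\zeta\in T$ the set $T$ is contained in the union of the closures of the active orthants at $\zeta$.
\end{lemma}
\begin{proof}
Let $\calX'=\{x\in\calX:(p_0\cdots p_r)(x)\neq0\}$, which is nonempty because $\calX$ is Zariski dense in the irreducible set $\calZ$.
Join any point of $\calX$ to a point of $\calX'$ by an analytic path in $\calX$.
The function $p_0\cdots p_r$ has finitely many zeros along this path, so $\calX'$ is dense in $\calX$.
Let $T$ be the closure of $\pi^{-1}(\calX')$.
The compact set $\pi(T)$ contains $\calX'$, hence also $\calX$.
The set $\pi^{-1}(\calX')$ is defined by strict sign conditions, so it is open.
Near $\zeta$, its points at which no $u_i$ vanishes are therefore dense in it, and these points lie in active orthants.
\end{proof}

\begin{proposition}\label{prop:local}
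There are finitely many regular maps $\Phi_j\colon\BB^d\times[0,1]\to\calZ\cup\{\infty\}$ and sets $A_j=\{x\in\BB^d:a_j(x)=0,\ b_j(x)\neq0\}$, with $a_j$ and $b_j\not\equiv0$ polynomials, such that:
\begin{enumerate}[(a)]
    \item $\Phi_j(\BB^d\times(0,1])\subseteq\rho(\Omega)$ and $\Phi_j(A_j\times\{0\})\subseteq\calX$.
    \item Every point of $\calX$ equals $\Phi_j(x,0)$ for some $j$ and some $x\in A_j$ with $\|x\|\leq1/2$.
    \item Each $\Phi_j(\cdot,0)$ is dominant as a rational map to $\calZ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\zeta\in T$ and an active orthant at $\zeta$.
After changing signs, this orthant is $\{u>0\}$.
Take $\kappa$ and $v$ from Lemma~\ref{lem:fold} with all indices folded, let $\xi=\D u(0)^{-1}(1,\ldots,1)^\top$, and define
\[
    \Phi(x,t)=\pi\big(\kappa(\delta x)+\delta t\xi\big).
\]
For small $\delta>0$, this map is regular on $\BB^d\times[0,1]$.
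Each $u_i$ is nonnegative at $\kappa(\delta x)$ and strictly increasing in the direction $\xi$, so $\Phi(x,t)\in\rho(\Omega)$ for $t>0$.
By Lemma~\ref{lem:fold}, the points $\kappa(\delta x)$ with $\|x\|\leq1/2$ fill a neighborhood of $\zeta$ in the closed orthant.
In particular, $\Phi(\cdot,0)$ is dominant.
By Lemma~\ref{lem:T} and compactness, finitely many of these neighborhoods cover $T$.

For each of the corresponding maps $\Phi$, partition $\BB^d$ according to the set $I$ of indices $i$ for which $v_i(\delta x)=0$.
Each part has the form $\{a=0,\ b\neq0\}$: take $a$ to be the sum of the squared numerators of $v_i(\delta x)$ over $i\in I$, and $b$ to be the product of the other numerators.
The signs of $u(\kappa(\delta x))$ are constant on each part, so $\Phi(\cdot,0)$ maps the part either into $\calX$ or into its complement.
Keeping the parts of the first kind gives the pairs $(\Phi_j,A_j)$.
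\end{proof}

\section{Gluing lifts}\label{sec:gluing}

In this section, we merge finitely many lifts into one.
We work with rational maps $\psi$ into $\RR^d$, where we can take linear combinations, and write $\widehat\psi=\rho\circ\psi$ whenever $g\circ\psi\not\equiv0$.
Note that $\widehat\psi$ can be regular at a pole of $\psi$.

\subsection{Perturbations that preserve the image}

Fix an integer $N$ larger than the degrees of $g$ and $g\rho$.
For $(p,q)\in\RR^d\times\RR$, let $G=G(p,q)=q^Ng(p/q)$.
This is a polynomial divisible by $q$.
Substituting $p+qG^2z$ for $p$ in the polynomials $G$ and $G\rho(p/q)$ changes them by $G^2A$ and $G^2B$ respectively, where $A$ and $B$ are polynomial in $(p,q,z)$ and vanish when $z=0$.
This gives the identities
\begin{align}\label{eq:identity}
    g\Big(\frac pq+G^2z\Big)=g\Big(\frac pq\Big)(1+GA), &&
    \rho\Big(\frac pq+G^2z\Big)=\frac{\rho(p/q)+GB}{1+GA}.
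\end{align}
If $(p,q)$ ranges over a bounded set, then $1+GA\geq1/2$ for all sufficiently small $z$.
In that case, whenever $G\neq0$, the segment from $p/q$ to $p/q+G^2z$ avoids $\{g=0\}$. Therefore,
\begin{equation}\label{eq:component}
    p/q \textrm{ and } p/q+G^2z \textrm{ lie in the same component of } \{g\neq0\}.
\end{equation}

\begin{definition}\label{def:H}
Let $\psi=p/q\colon\RR^m\dashrightarrow\RR^d$ be written in lowest terms, with $g\circ\psi\not\equiv0$.
If $\psi$ is dominant, let $H_\psi=G(p,q)\det(\Delta\Delta^\top)$, where $\Delta=q^2\D\psi$.
Otherwise, let $H_\psi=G(p,q)$.
\end{definition}

Thus $H_\psi$ is a nonzero polynomial divisible by $q$.
For dominant $\psi$, we have $H_\psi(x)\neq0$ if and only if $\psi$ is regular at $x$, $g(\psi(x))\neq0$, and $\psi$ is a submersion at $x$.

\begin{lemma}\label{lem:stable}
Let $\psi$ be as in Definition~\ref{def:H}, let $H=H_\psi$, and let $K\subseteq\RR^m$ be compact and nonempty.
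There is $\epsilon>0$ such that the following hold for $\psi'=\psi+H^6r$, whenever $r$ is regular on $K$ and $\|r\|\leq\epsilon$ on $K$.
\begin{enumerate}[(a)]
    \item If $\widehat\psi$ is regular at $x\in K$ with value in $\calX$, then so is $\widehat{\psi'}$. If moreover $H(x)=0$, then the two values agree.
    \item Suppose $\psi$ is dominant and $K=\BB(c,2\delta)$. For every $x\in\BB(c,\delta)$ with $H(x)\neq0$, there is $x'\in K$ with $H(x')\neq0$ and $\psi'(x')=\psi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply~\eqref{eq:identity} with $z=(H^6/G^2)r$.
This map is regular and uniformly small on $K$, and it vanishes wherever $H$ does.
The first identity shows that $g\circ\psi'\not\equiv0$.
The second shows that $\widehat{\psi'}$ is regular at $x$, and that it equals $\widehat\psi(x)$ there if $H(x)=0$.
If $H(x)\neq0$, then $\psi(x)\in\Omega$, and so $\psi'(x)\in\Omega$ by~\eqref{eq:component}.

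(b) Put $\lambda=|H(x)|$, which is bounded uniformly in $x$.
Below, $C$ denotes constants that depend only on $\psi$ and $K$.
For a small constant $\theta>0$, the ball $\BB(x,\theta\lambda^4)$ lies in $K$, and $\lambda/2\leq|H|\leq2\lambda$ on it.
Since $q$ divides $H$, we have $\|\D^2\psi\|\leq C\lambda^{-3}$ on this ball.
Since $\det(\Delta\Delta^\top)$ divides $H$, the right inverse $L=q^2\Delta^\top(\Delta\Delta^\top)^{-1}$ of $\D\psi(x)$ satisfies $\|L\|\leq C\lambda^{-1}$.
For $\|y\|\leq\theta\lambda^4$, define
\[
    \Gamma(y)=-L\big(\psi'(x+y)-\psi(x)-\D\psi(x)y\big).
\]
Then $\|\Gamma(y)\|\leq C\lambda^{-1}(\theta^2\lambda^5+\epsilon\lambda^6)$.
This is at most $\theta\lambda^4$ if we choose first $\theta$ and then $\epsilon$ small, independently of $x$.
Brouwer's theorem gives $y$ with $\Gamma(y)=y$.
Applying $\D\psi(x)$ to this equation yields $\psi'(x+y)=\psi(x)$.
\end{proof}

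\subsection{A rational path through all components}

The local lifts will be attached to a single path in $\calX$.
Paths of this kind are also central in~\cite{F18,FU23}.

\begin{lemma}\label{lem:path}
There is a rational map $\alpha\colon\RR\dashrightarrow\RR^d$ such that $\alpha(t)\in\Omega$ for all $t\in[-1,1]$ except finitely many interior points, $\alpha$ visits every component of $\Omega$ during $(-1,1)$, and $\widehat\alpha$ is regular on $[-1,1]$ with values in $\calX$.
\end{lemma}
\begin{proof}
Concatenate analytic paths to obtain a continuous path $\gamma\colon[-1,1]\to\calX$ whose endpoints and breakpoints lie in $\rho(\Omega)$, and which visits the image of each component of $\Omega$ at an interior time.
It leaves $\calZ_0$ only at finitely many times $t_i$, and it is analytic near each of them.
The path $\rho^{-1}\circ\gamma$ is continuous with values in $\Omega$ away from the $t_i$, and is meromorphic near them.
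Write it as $p/q$, where $q$ is a positive power of $\prod_i(t-t_i)$, and $p$ is continuous on $[-1,1]$ and analytic near the $t_i$.

The continuous function $qG(p,q)^2$ vanishes only at the $t_i$, and only to finite order.
Hence $|qG^2|\geq c|q|^k$ for some $c>0$ and some integer $k$.
Hermite interpolation gives a polynomial map $p_1$ such that $(p-p_1)/q^k$ extends continuously to $[-1,1]$.
Approximate this quotient uniformly by a polynomial map $w$, and set $\alpha=(p_1+q^kw)/q$.
Away from the $t_i$, we then have $\alpha=p/q+G^2z$ with $z$ as uniformly small as we wish.

By~\eqref{eq:component}, the points $\alpha(t)$ and $\rho^{-1}(\gamma(t))$ lie in the same component of $\Omega$ whenever $t$ is not one of the $t_i$.
By~\eqref{eq:identity}, we have $\widehat\alpha(t)\to\gamma(t_i)\in\calX$ as $t\to t_i$.
A univariate rational function with a finite limit at a point is regular there.
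\end{proof}

\subsection{The gluing construction}

Define $\beta\colon\RR^m\to\BB^m$ by $\beta(y)=2y/(1+\|y\|^2)$.
This map is regular and surjective, and has finite fibers.

\begin{proposition}\label{prop:gluing}
Suppose $\calX=\bigcup_{j=1}^k\varphi_j(\RR^m)$ for dominant regular maps $\varphi_j\colon\RR^m\to\calZ$.
Then $\calX$ is a regular image of $\BB^m\setminus E$ for a finite set $E$.
If each $\varphi_j$ has the form $\Psi_j\circ\beta$ with $\Psi_j$ regular on $\BB^m$, we can take $E=\emptyset$.
\end{proposition}
\begin{proof}
We move the lifts into disjoint small balls by inversions, join them continuously to the path of Lemma~\ref{lem:path}, and approximate the result.

\emph{Placing the lifts.}
The rational maps $\chi_j=\rho^{-1}\circ\varphi_j$ are dominant.
Choose a ball $N_j=\BB(y_j,\eta_j)$ on which $H_{\chi_j}$ has no zero.By listing each $\varphi_j$ twice, with disjoint balls for the two copies, we may assume that
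\begin{equation}\label{eq:twice}
    \calX=\bigcup_{j=1}^k\varphi_j(\RR^m\setminus N_j).
\end{equation}
The set $\chi_j(N_j)$ lies in a single component $\Omega_j$ of $\Omega$.

Let $\psi_0(x)=\alpha(x_1)$, so that $\widehat{\psi_0}$ is regular on $\BB^m$ with values in $\calX$.
Choose disjoint balls $\BB(c_j,3\delta)$ in the interior of $\BB^m$ such that $H_{\psi_0}$ has no zero on them and $\psi_0$ maps the $j$th one into $\Omega_j$.
For $j\geq1$, set
\begin{align*}
    \iota_j(x)=y_j+\delta\eta_j\frac{x-c_j}{\|x-c_j\|^2}, && \psi_j=\chi_j\circ\iota_j.
\end{align*}
The inversion $\iota_j$ maps $\{\|x-c_j\|\geq\delta\}$ into $N_j$, and maps $\{0<\|x-c_j\|<\delta\}$ onto $\RR^m\setminus N_j$.
By the description following Definition~\ref{def:H}, all real zeros of $H_{\psi_j}$ lie in $\BB(c_j,\delta)$.
The map $\widehat{\psi_j}=\varphi_j\circ\iota_j$ is regular with values in $\calX$ at every point other than $c_j$.

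Let $E$ be the set of those $c_j$ at which $\widehat{\psi_j}$ fails to be regular with value in $\calX$.
Since $\Omega$ is closed in $\{g\neq0\}$, each $c_j\in E$ is a zero of $H_{\psi_j}$.
Clearing denominators shows that $\beta\circ\iota_j$ is regular at $c_j$ with value $0$.
Hence $E=\emptyset$ if each $\varphi_j$ equals $\Psi_j\circ\beta$.

\emph{A continuous model.}
Cover $\BB^m$ by the following compact sets: the balls $K_j=\BB(c_j,2\delta)$ for $j\geq1$, the shells $\{2\delta\leq\|x-c_j\|\leq3\delta\}$, and the closure $K_0$ of what remains.
The restriction of $\psi_j$ to the inner boundary of the $j$th shell is null-homotopic in $\Omega_j$, because it factors through $N_j$.
The restriction of $\psi_0$ to the outer boundary is also null-homotopic in $\Omega_j$, because it extends to $\BB(c_j,3\delta)$.
As $\Omega_j$ is path-connected, these boundary values extend to a continuous map $\psi_*$ from the union of the shells into $\Omega$.

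\emph{Interpolation and approximation.}
For $0\leq j\leq k$, let $h_j=H_{\psi_j}^6$ and $\ell_j=\prod_{i\neq j}h_i$, and let $h=\prod_ih_i$.
The real zero sets of the $h_j$ are pairwise disjoint, so $W=\sum_i\ell_i^2$ is positive on $\RR^m$.
Define
\begin{align*}
    \psi_\flat=\frac1W\sum_{i=0}^k\ell_i^2\psi_i, &&
    r_j=\frac{\psi_\flat-\psi_j}{h}=\sum_{i\neq j}\frac{\ell_i(\psi_i-\psi_j)}{h_iW}.
\end{align*}
The map $r_j$ is regular on $K_j$.
Indeed, for $i\neq j$, the polynomial $h_i$ has no zero on $K_j$, so $\psi_i$ is regular there.
Also, $\ell_i\psi_j$ is polynomial, because the denominator of $\psi_j$ divides $h_j$.

On the shells $h$ has no zero.
The maps $r_j$ on the sets $K_j$ and the map $(\psi_\flat-\psi_*)/h$ on the shells therefore fit together to form a continuous map on $\BB^m$.
Let $w$ be a polynomial map approximating it uniformly, and set $\psi=\psi_\flat-hw$.
Then
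\[
    \psi=\psi_j+H_{\psi_j}^6\,\ell_j(r_j-w)\qquad\textrm{for } j=0,\ldots,k.
\]
If the approximation is good enough, Lemma~\ref{lem:stable} applies on every $K_j$.
Moreover, $\psi$ is regular on the shells and maps them into $\Omega$, because it is close to $\psi_*$, whose image is a compact subset of $\Omega$.
By Lemma~\ref{lem:stable}(a), the map $\widehat\psi$ is regular on $\BB^m\setminus E$ and sends this set into $\calX$.

\emph{Surjectivity.}
By~\eqref{eq:twice}, every point of $\calX$ equals $\widehat{\psi_j}(x)$ for some $j\geq1$ and some $x$ with $0<\|x-c_j\|<\delta$.
If $H_{\psi_j}(x)=0$, this point is $\widehat\psi(x)$ by Lemma~\ref{lem:stable}(a).
Otherwise, by Lemma~\ref{lem:stable}(b), it is $\widehat\psi(x')$ for some $x'\in K_j$ with $H_{\psi_j}(x')\neq0$, and such an $x'$ is not in $E$.
\end{proof}

To remove the set $E$, we use a theorem of Fernando and Gamboa.

\begin{proposition}[\cite{FG03}]\label{prop:FG}
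For $m\geq2$, the complement of any finite subset of $\RR^m$ and the open orthant $\RR^m_{>0}$ are polynomial images of $\RR^m$.
\end{proposition}

\begin{corollary}\label{cor:gluing}
If $m\geq2$ and $\calX$ is a finite union of images of dominant regular maps $\RR^m\to\calZ$, then $\calX$ is a regular image of $\RR^m$.
\end{corollary}
\begin{proof}
For finite $E$, the set $\BB^m\setminus E=\beta(\RR^m\setminus\beta^{-1}(E))$ is a regular image of $\RR^m$ by Proposition~\ref{prop:FG}.
Compose with the map from Proposition~\ref{prop:gluing}.
\end{proof}

\section{Analysis of regular and polynomial images}\label{sec:proofs}

We now prove the results stated in Section~\ref{sec:main}.

\subsection{Proof of Theorem~\ref{thm:regular} (regular images)}

Clearly (c) implies (a), and (a) implies (b) by taking images of segments.
Assume (b), and take $\Phi_j$, $a_j$ and $b_j$ from Proposition~\ref{prop:local}.
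For $(y,s)\in\RR^d\times\RR$, write $x=\beta(y)$ and define
\begin{align*}
    \theta_j=a_j(x)^2+\big(s\,b_j(x)-1\big)^2, &&
    \varphi_j(y,s)=\Phi_j\Big(x,\frac{\theta_j}{1+\theta_j}\Big).
\end{align*}
We have $\theta_j=0$ exactly when $x\in A_j$ and $s=1/b_j(x)$.
By Proposition~\ref{prop:local}(a), the regular map $\varphi_j$ takes values in $\calX$, and its image contains $\Phi_j(A_j\times\{0\})$.
By part (b), these images cover $\calX$.
The map $(y,s)\mapsto(x,\theta_j/(1+\theta_j))$ is dominant because $b_j\not\equiv0$, and $\Phi_j$ is dominant by part (c).
Hence $\varphi_j$ is dominant.
Corollary~\ref{cor:gluing} with $m=d+1$ shows that $\calX$ is a regular image of $\RR^{d+1}$.

If $\calX$ is compact, then $\Phi_j(\BB^d\times\{0\})\subseteq\calX$ by continuity.
Applying Proposition~\ref{prop:gluing} with $m=d$ and $\Psi_j=\Phi_j(\cdot,0)$ shows that $\calX$ is a regular image of $\BB^d$.
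Finally, $\BB^d$ is the image of $\RR^d$ under $\beta$, and of $\Sph^d$ under a coordinate projection. \qed

\subsection{Proof of Theorem~\ref{thm:plane} (the plane)}

We first give the obstruction, in all dimensions.
The argument is in the spirit of~\cite{Jelonek}.

\begin{lemma}\label{lem:uniruled}
Let $d\geq2$, and let $\calX$ be the image of a regular map $\varphi\colon\RR^d\to\RR^d$.
Every $(d-1)$-dimensional component of the complex Zariski closure of $\overline{\calX}\setminus\calX$ is uniruled.
\end{lemma}
\begin{proof}
Choose a composition $\sigma\colon\widetilde V\to\PP^d$ of blow-ups along smooth centers such that $\varphi\circ\sigma$ extends to a morphism $\widetilde\varphi\colon\widetilde V\to\PP^d$.
Since $\widetilde V(\RR)$ is compact and maps onto $\PP^d(\RR)$, every $x\in\overline{\calX}$ equals $\widetilde\varphi(\zeta)$ for some real point $\zeta$.
If $\sigma(\zeta)\in\RR^d$, then $x=\varphi(\sigma(\zeta))\in\calX$.
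Hence $\overline{\calX}\setminus\calX\subseteq\widetilde\varphi(D)$, where $D$ is the preimage under $\sigma$ of the hyperplane at infinity.
Each complex component of $D$ is birational to that hyperplane or to the exceptional divisor of one of the blow-ups, so it is uniruled.
A component as in the statement is the image of a component of $D$ under a generically finite map, so it is uniruled too.
\end{proof}

A uniruled curve has genus zero.
If it has infinitely many real points, then it has a rational parametrization over $\RR$.
Since any isolated points can be covered by lines, this proves that the conditions in Theorem~\ref{thm:plane} are necessary.

\begin{remark}[Sharpness]\label{rmk:sharp}
Let $d\geq2$.
A smooth hypersurface of degree at least $d+1$ in complex projective $d$-space is not uniruled.
Hence the convex set $\{x\in\RR^d:\sum_ix_i^{2d}<1\}$ is not a regular image of $\RR^d$.
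For $d=1$, a bounded regular function on $\RR$ has the same limit at $\pm\infty$, so its image is not an open interval.
Thus $d+1$ is optimal in Theorem~\ref{thm:regular} for every $d$.
\end{remark}

We turn to sufficiency.
By Corollary~\ref{cor:gluing}, it is enough to cover $\calX$ by the images of finitely many dominant regular maps $\RR^2\to\calX$.
Punctured closed disks and bounded open rectangles are regular images of $\RR^2$ by Proposition~\ref{prop:FG}: compose with $\beta$ for the former, and apply $s\mapsto s/(1+s)$ in each coordinate for the latter.
We may therefore use them, as well as closed disks, as domains.

Use the notation of Section~\ref{sec:cover}.
Fix $\zeta\in T$ and an active quadrant $\{u>0\}$ at $\zeta$.
Call an index $i\in\{1,2\}$ \emph{missing} if, near $\zeta$, the edge $\{u_i=0,\ u_{3-i}>0\}$ is not mapped into $\calX$.
That edge is then mapped into $(\overline{\calX}\setminus\calX)\cup\{\infty\}$.

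\emph{Straightening the missing edges.}
Let $i$ be missing, and let $C\subseteq V$ be the irreducible curve with local equation $u_i=0$.
It is geometrically irreducible, because $\zeta$ is a smooth real point of it.
Here $\pi$ comes from a birational morphism between smooth projective surfaces.
If this morphism contracts $C$, then $C$ has genus zero.
Otherwise, it maps $C$ birationally onto a curve containing infinitely many points of $\overline{\calX}\setminus\calX$, so $C$ has genus zero by hypothesis.
In both cases, the normalization of $C$ is the real projective line.
There is thus a curve $\gamma_i$, regular at $0$, with
\[
    \gamma_i(0)=0,\qquad u_i\circ\gamma_i=0,\qquad (u_{3-i}\circ\gamma_i)'(0)=1.
\]
If $i$ is not missing, let $\gamma_i$ be the linear map with $(u_i\circ\gamma_i)'(0)=0$ and $(u_{3-i}\circ\gamma_i)'(0)=1$.

Set $\omega(x)=\gamma_2(x_1)+\gamma_1(x_2)$.
The differential of $u\circ\omega$ at $0$ is the identity.
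For missing $i$, the function $u_i\circ\omega$ vanishes on $\{x_i=0\}$, so it equals $x_i$ times a regular function that is positive at $0$.
Hence the local coordinates
\[
    \widetilde u_i=x_i\ \textrm{ if $i$ is missing},\qquad \widetilde u_i=u_i\circ\omega\ \textrm{ otherwise},
\]
have the same signs as $u\circ\omega$ near $0$.

\emph{Folding along the other edges.}
Apply Lemma~\ref{lem:fold} to $\widetilde u$, folding the indices that are not missing.
The resulting map $\kappa$ preserves the coordinate $x_i$ for each missing $i$.
If no index is missing, let $U=\BB(0,\delta)\setminus\{0\}$.
Otherwise, let $U=\{x\in(-\delta,\delta)^2:x_i>0\textrm{ for all missing } i\}$.
For small $\delta$, the set $\omega(\kappa(U))$ lies in the closed quadrant with its vertex and missing edges removed, and it contains all points of that set near $\zeta$.
Thus $\pi\circ\omega\circ\kappa$ is a dominant regular map from $U$ into $\calX$.

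If $\pi(\zeta)\in\calX$, we cover the vertex by one more map.
Let $\xi=\D u(0)^{-1}(1,1)^\top$ and let $\xi'$ be linearly independent of $\xi$.
For small $\delta$, the dominant map
\[
    x\mapsto\pi\big(\delta x_1^2(\xi+\delta x_2\xi')\big)
\]
sends $\BB^2$ into $\calX$ and attains the value $\pi(\zeta)$.

Taken over all active quadrants at $\zeta$, these maps cover $\calX\cap\pi(T_\zeta)$ for some neighborhood $T_\zeta$ of $\zeta$ in $T$.
By Lemma~\ref{lem:T}, finitely many of them cover $\calX$. \qed

\subsection{Proof of Theorem~\ref{thm:ball} (polynomial images of balls)}

Necessity is clear.
For sufficiency, we let one coordinate act as a clock and visit the local lifts in turn, as Fernando and Ueno do with their bricks~\cite{FU23}.
Our local lifts have denominators, and we choose the clock so that it also inverts them.

Here $\rho$ is the identity, so $\Omega$ is an open subset of $\RR^n$ contained in $\calX$.
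Since $\calX$ is compact, the maps $\Phi_j$ of Proposition~\ref{prop:local} are regular maps $\BB^n\times[0,1]\to\calX$.
Each sends the connected set $\BB^n\times(0,1]$ into one component $\Omega_j$ of $\Omega$.

\emph{A continuous model.}
We construct a continuous map $M\colon\BB^n\times\RR\to\calX$, regarding its second argument $\tau$ as time.
Follow the path $\alpha$ of Lemma~\ref{lem:path}, independently of $x$.
For each $j$, pause at a moment when $\alpha$ is in $\Omega_j$ and make the following excursion:
\begin{enumerate}[(i)]
    \item move along a path in $\Omega_j$ to $\Phi_j(0,1)$;
    \item run through the maps $\Phi_j(\lambda x,1)$ as $\lambda$ goes from $0$ to $1$;
    \item run through the maps $\Phi_j(x,t^2)$ as $t$ goes from $-1$ to $1$;
    \item reverse steps (ii) and (i), and resume following $\alpha$.
\end{enumerate}
On each stage, let the parameter be an affine function of $\tau$.
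Start at $\tau=1$, and keep $M$ constant before the start and after the end.

By construction, there is a finite set $\Lambda\subset(0,\infty)$ such that $M(x,\tau)\in\Omega$ whenever $\tau\notin\Lambda$.
Each $\Phi_j(\cdot,0)$ equals $M(\cdot,c)$ for some $c\in\Lambda$.
For $x\in\BB^n$ and $\tau$ in a closed interval around $c\in\Lambda$, we have
\[
    M(x,\tau)=P_c(x,\tau)/Q_c(x,\tau),
\]
where $P_c$ and $Q_c$ are polynomial and $Q_c>0$ there.

\emph{The clock.}
Let $Q(x)=\prod_{c\in\Lambda}Q_c(x,c)$, which is positive on $\BB^n$.
From now on, $\tau$ denotes the polynomial $\tau=sQ(x)\in\RR[x,s]$, and we view $M$, $P_c$ and $Q_c$ as functions of $(x,s)$.
Choose $R$ so large that the ellipsoid
\[
    \calE=\{(x,s):\|x\|^2+s^2/R^2\leq1\}
\]
contains $(x,c/Q(x))$ for all $\|x\|\leq1/2$ and all $c\in\Lambda$.
By Proposition~\ref{prop:local}(b),
\begin{equation}\label{eq:slices}
    M\big(\{(x,s)\in\calE:\tau\in\Lambda\}\big)=\calX.
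\end{equation}
The distance from $M$ to $\RR^n\setminus\Omega$ is continuous on $\calE$.
It is positive where $\tau\notin\Lambda$, and semialgebraic where $\tau$ is close to $\Lambda$.
By the \L{}ojasiewicz inequality~\cite[Cor.~2.6.7]{BCR} and compactness, there are $\epsilon>0$ and an integer $k\geq1$ such that
\begin{align}\label{eq:margin}
    \mathrm{dist}(M,\RR^n\setminus\Omega)\geq2\epsilon|h|\ \textrm{ on }\calE, && \textrm{where } h=\prod_{c\in\Lambda}(\tau-c)^k.
\end{align}

\emph{Removing the denominators.}
Fix $c\in\Lambda$ and work in $\RR[x,s]$ modulo $\tau-c$.
There $Q$ is invertible, because $sQ\equiv c\neq0$.
The polynomial $Q_c(x,\tau)$ is congruent to the factor $Q_c(x,c)$ of $Q$, so it is invertible too.
It is therefore also invertible modulo $(\tau-c)^k$.
The ideals generated by the $(\tau-c)^k$ are pairwise comaximal.
By the Chinese remainder theorem, there is a polynomial map $P$ with
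\[
    Q_cP\equiv P_c\pmod{(\tau-c)^k}\qquad\textrm{for all } c\in\Lambda.
\]
Consequently, $(M-P)/h$ extends continuously to $\calE$.
Let $w$ be a polynomial map within $\epsilon$ of it on $\calE$, and set $\varphi=P+hw$.
Then $\|\varphi-M\|\leq\epsilon|h|$ on $\calE$.

Where $h\neq0$, the bound~\eqref{eq:margin} shows that $\varphi$ takes values in $\Omega$.
Where $h=0$, we have $\varphi=M$.
Together with~\eqref{eq:slices}, this gives $\varphi(\calE)=\calX$.
Finally, $\calE$ is a linear image of $\BB^{n+1}$. \qed

\subsection{Proof of Corollary~\ref{cor:cones} (polynomial images of linear spaces)}

The set $\calX$ has nonempty interior.
Fix $v\in K$.
For $x,x'\in\calX$ and large $\lambda$, the path $(1-t)x+tx'+\lambda t(1-t)v$ lies in $x+K$ for $0<t\leq1/2$, and in $x'+K$ for $1/2\leq t<1$.
Theorem~\ref{thm:regular} therefore gives a regular map $\psi=p/q$ from $\RR^{n+1}$ onto $\calX$.

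Continuous semialgebraic maps on $\RR^{n+1}$ have polynomial growth~\cite[Prop.~2.6.2]{BCR}.
Hence there is a polynomial $\mu$ such that $\mu(y)v-\psi(y)\in K$ for all $y$.
Define
\[
    \varphi(y,s)=\psi(y)+\big(1-sq(y)\big)^2\big(\mu(y)v-\psi(y)\big)=s(2-sq)\,p+(1-sq)^2\mu v.
\]
The first expression shows that $\varphi$ takes values in $\calX$ and that $\varphi(y,1/q(y))=\psi(y)$.
The second shows that $\varphi$ is polynomial. \qed

\section{Conclusions and future work}

For semialgebraic sets with nonempty interior, we showed that connectedness by analytic paths characterizes the regular images of linear spaces (Theorem~\ref{thm:regular}).
Together with compactness, it characterizes the polynomial images of balls (Theorem~\ref{thm:ball}).
One extra parameter always suffices, and for regular images in the plane we determined when it is needed (Theorem~\ref{thm:plane}).
Several questions remain.

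\begin{enumerate}[(a)]
    \item \textbf{Polynomial images of $\RR^m$:} The polynomial half of Gamboa's question is not settled here. Which conditions at infinity should replace the cone in Corollary~\ref{cor:cones}?

    \item \textbf{Unirational closures:} Does the criterion of Theorem~\ref{thm:regular} hold for every set whose Zariski closure is unirational? By Remark~\ref{rmk:scope}, this is the only remaining case of the regular problem.

    \item \textbf{Fewer parameters:} Can $\BB^{n+1}$ be replaced by $\BB^n$ in Theorem~\ref{thm:ball}? What is the analogue of Theorem~\ref{thm:plane} in higher dimensions?

    \item \textbf{Degrees and landscapes:} Our proofs give no degree bounds. Also, the glued lifts need not be open everywhere, so they may create spurious local minima in~\eqref{eq:Q}, see~\cite{LKB}. Which sets have regular lifts to a linear space that are open and of moderate degree?
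\end{enumerate}

\appendix

\section{Rational charts on blow-ups}

The following fact goes back to Gromov~\cite{Gromov}; see also~\cite{BHSV}.
We include the argument to confirm that the charts are defined over $\RR$.

\begin{lemma}\label{lem:plain}
Let $V$ be obtained from $\PP^d$ by finitely many blow-ups along smooth centers defined over $\RR$.
Every real point of $V$ has a Zariski neighborhood that is isomorphic over $\RR$ to an open subset of $\Aff^d$.
\end{lemma}
\begin{proof}
By induction, it suffices to consider the blow-up of an open subset of $\Aff^d$ along a smooth irreducible center $Y$ through $0$, of dimension $k\leq d-2$.
A real point above $0$ is represented by a real vector $e\notin\mathrm{T}_0Y$.

Let $\overline Y$ be the Zariski closure of $Y$ in $\Aff^d$.
The closed cone over $\overline Y$ with vertex $0$ has dimension at most $k+1$.
Hence the complex kernel of a general real linear map $\ell\colon\Aff^d\to\Aff^{k+1}$ meets this cone only at $0$.
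A general $\ell$ is also injective on $\mathrm{T}_0Y\oplus\RR e$.
For such a map, the restriction of $\ell$ to $\overline Y$ is finite, and its fiber over $0$ is the reduced point $0$.
By Nakayama's lemma, this restriction is a closed embedding over a Zariski neighborhood of $0$.
Its image there is a smooth hypersurface $\{a=0\}$.

Complete $y=\ell(x)$ to linear coordinates $(y,z)$.
Near $0$, the ideal of $Y$ is generated by $a(y)$ and the entries of $z-b(y)$, for some map $b$ that is regular at $0$.
The chart of the blow-up on which $a$ generates the exceptional ideal is
\[
    (y,w)\mapsto\big(y,\ b(y)+a(y)w\big),
\]
and its domain is an open subset of $\Aff^d$.
This chart contains the point represented by $e$, because the injectivity of $\ell$ on $\mathrm{T}_0Y\oplus\RR e$ gives $\D a(0)[\ell(e)]\neq0$.
\end{proof}

\end{document}
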